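\documentclass{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{obs}[lemma]{Observation}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{example}{Example}

\newcommand{\Val}{\operatorname{Val}}
\newcommand{\Done}{\mathsf{Done}}
\newcommand{\Open}{\mathsf{Open}}
\newcommand{\Hint}{\mathsf{Hint}}
\newcommand{\Gate}{\mathsf{Gate}}
\newcommand{\Claim}{\mathsf{Claim}}
\newcommand{\Locate}{\mathsf{Locate}}
\newcommand{\Advance}{\mathsf{Advance}}
\newcommand{\true}{\mathrm{true}}
\newcommand{\stale}{\mathrm{stale}}
\newcommand{\busy}{\mathrm{busy}}
\newcommand{\eps}{\varepsilon}
\newcommand{\kw}[1]{\textbf{#1}}
\newcommand{\topic}[1]{\vspace{0.04in}\noindent{\bf #1}}

\title{The Solo Step Complexity of Consensus Is Logarithmic}
\author{Claude}
\date{Autonomous unpublished manuscript}

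\begin{document}
\maketitle

\begin{abstract}
We study how quickly asynchronous processes can reach consensus through shared memory once contention among them ends. The solo step complexity of an algorithm is the largest number of steps that a process needs in order to decide when it runs alone from an arbitrary reachable configuration. For deterministic consensus among $n$ processes using read/write registers, the known algorithms take a linear number of solo steps, and a logarithmic lower bound was known for anonymous processes. We show that the answer is $\Theta(\log n)$, with or without identifiers. We give an anonymous binary consensus algorithm that takes $O(\log n)$ solo steps, and we extend it to arbitrary input values when identifiers are available. We also prove that $\log_2 n-O(\log\log n)$ solo steps are necessary, even with identifiers and unboundedly many swap objects of unbounded size.
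\end{abstract}

\section{Introduction}

Asynchronous processes that communicate by reading and writing shared registers cannot solve consensus deterministically if they must terminate under every schedule~\cite{FLP85,LA87}. A standard response is to separate safety from progress. An \emph{obstruction-free} algorithm~\cite{HLM03} is safe under every schedule, but it promises a decision only to a process that runs alone for long enough. A separate mechanism, such as backoff or an eventual leader, supplies the period of quiet. The length of the period that is needed is the algorithm's \emph{solo step complexity}. It is measured from every reachable configuration, so it includes the cost of recovering from whatever contention came before.

In the classical algorithms this cost is linear in the number $n$ of processes. Processes race through an unbounded sequence of rounds, and a process that has fallen behind reads one register per competitor to learn how far the race has gone. Keeping the current round in a single register does not work, since a delayed writer can replace it with an arbitrarily old one. In fact, reading the maximum of unboundedly many written numbers takes $\Omega(n)$ solo steps in every implementation from registers~\cite{JTT00,AAC12}. That bound does not apply to consensus, whose outcome is fixed once and for all. For consensus, Attiya, Ben-Baruch and Hendler~\cite{ABH16} proved a lower bound of $\Omega(\log n)$ when processes are anonymous. This left an exponential gap. For processes with identifiers, we know of no earlier result that excludes either a constant or a linear answer.

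Our main contribution is to close both gaps: \emph{the solo step complexity of binary consensus from registers is $\Theta(\log n)$, whether or not processes have identifiers}. The lower bound (Theorem~\ref{thm:lower}) holds for all historyless objects. We prove it by a valency argument, which finds a long sequence of nested consensus problems inside any fast algorithm. The upper bound (Theorem~\ref{thm:upper}) is, to our knowledge, the first that is sublinear. It replaces the sequence of rounds by a tree of depth $O(n)$, in which a process that has fallen behind can finish without finding out how far the others have gone. With identifiers, the same bound holds for arbitrary input values (Theorem~\ref{thm:multi}). The algorithm uses an unbounded number of registers, some of which hold unbounded integers.

\section{Related Work}

We review what is known about the cost of consensus and of neighboring problems, and then identify the techniques on which our proofs build.

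\topic{Obstruction-free consensus.} Algorithms with $O(n)$ solo steps follow from the round structure of Aspnes and Herlihy~\cite{AH90} and from shared-memory versions of Paxos~\cite{GL03}. Attiya, Guerraoui, Hendler and Kuznetsov~\cite{AGHK09} made a systematic study of the time complexity of obstruction-free implementations. The work closest to ours is the $\Omega(\log n)$ bound for anonymous binary consensus~\cite{ABH16}. We show that this bound is tight and that it does not depend on anonymity.

\topic{Other costs of consensus.} Obstruction-free consensus requires $n-1$ registers~\cite{Zhu16}, and in fact $n$~\cite{EGZ18}. Randomized consensus against a strong adversary takes $\Theta(n^2)$ expected steps in total~\cite{AC08}. Neither bound determines the length of a solo execution.

\topic{Leader election.} Logarithmic and nearly logarithmic lower bounds on the solo step complexity of leader election are known when contention is bounded~\cite{AGN21,AEF25}. Alistarh and Ellen~\cite{AE26} recently showed that a constant number of solo steps suffices when it is not. Our lower bound therefore separates consensus from leader election under this measure.

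\topic{Lower bound techniques.} Valency arguments are due to Fischer, Lynch and Paterson~\cite{FLP85}, and covering arguments to Burns and Lynch~\cite{BL93}. We follow Zhu~\cite{Zhu16} in attaching a valency to each set of processes, and our Lemma~\ref{lem:remove} adapts a lemma of his. Fixing, one at a time, the objects that a sleeping process will access is the perturbation method of Jayanti, Tan and Toueg~\cite{JTT00}. Aspnes, Censor-Hillel, Attiya and Hendler~\cite{ACAH16} obtained logarithmic bounds from a limited number of perturbations, and Lemma~\ref{lem:halve} is an argument of that kind. The new ingredient is the construction that makes consensus perturbable in the first place.

\topic{Algorithmic techniques.} Our gates are a five-valued version of adopt-commit objects~\cite{Gaf98}, implemented by two rounds of approximate agreement with multi-writer bits, in the manner of Schenk~\cite{Sch95}. We also use conflict detectors, introduced by Aspnes and Ellen~\cite{AE14}. That a maximum over a bounded range can be read in logarithmic time was shown by Aspnes, Attiya and Censor-Hillel~\cite{AAC12}. Our bound on the depth of the tree comes from leaving one process behind at each level, as in Peterson's filter lock~\cite{Pet81}.

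\section{Asynchronous Shared Memory}

In this section we describe the model. Informally, processes take turns accessing shared objects, one access at a time, in an order chosen by an adversary.

\begin{definition}
A system consists of $n$ deterministic \emph{processes} and a set of shared \emph{objects}. In one \emph{step}, a process either \emph{reads} an object or \emph{updates} it, replacing its value by a value of the process's choice. If the object is a \emph{register}, an update returns nothing. If it is a \emph{swap object}, an update returns the previous value. A \emph{configuration} consists of the states of the processes and the values of the objects. An \emph{execution} is a sequence of steps, and $C\alpha$ denotes the configuration that results from the finite execution $\alpha$ starting at $C$. A configuration is \emph{reachable} if it results from an execution that starts at an initial configuration.
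\end{definition}

Local computation is free, and there is no bound on the number or size of the objects. Processes know $n$. An algorithm is \emph{anonymous} if all processes run the same program and have no identifiers. A swap object simulates, step for step, a register or any other \emph{historyless} object~\cite{FHS98}, meaning one whose value depends only on the last nontrivial operation applied to it.

\begin{definition}
In \emph{consensus}, each process starts with an input and may \emph{decide} a value, after which it takes no steps. All decided values must be equal (\emph{agreement}) and must be the input of a participating process (\emph{validity}). In \emph{binary} consensus the inputs are $0$ and $1$. An algorithm has \emph{solo step complexity} at most $T$ if, from every reachable configuration, every process that runs alone has decided after at most $T$ steps.
\end{definition}

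\section{General Lower Bound}\label{sec:lower}

We begin with the lower bound, which allows identifiers and swap objects.

\begin{theorem}\label{thm:lower}
If a binary consensus algorithm for $n$ processes uses registers and swap objects and has solo step complexity at most $T$, then
\[n\leq T(T+1)2^{T+1}+2T+3\,.\]
Hence $T\geq\log_2n-2\log_2\log_2n-O(1)$.
\end{theorem}

Section~\ref{ssec:lowerproof} contains the proof, and Section~\ref{ssec:hyp} examines the hypotheses.

\subsection{Proof of the Lower Bound}\label{ssec:lowerproof}

We would like to suspend a process just before it updates a given object, while the other processes can still reach either outcome. Lemma~\ref{lem:dichotomy} shows that when this is impossible, being about to update that object is itself a decision, in a consensus problem nested inside the original one. Lemma~\ref{lem:phase} uses this dichotomy to find a \emph{layer} of objects, one of which must be updated before a certain outcome can occur. Each layer costs at most $T+1$ processes, so there are about $n/T$ disjoint layers. We then complete the nested problems from the inside out. As we do so, a sleeping process must be ready to update one layer after another (Lemma~\ref{lem:layer}), and in $T$ steps it can do this for at most $T2^T$ layers (Lemma~\ref{lem:halve}).

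Fix an algorithm as in the theorem. Let $P$ be a set of processes and $H$ a set of objects. A \emph{$(P,H)$-execution} is one in which only processes of $P$ take steps and no object of $H$ is updated. We write $S(C,P,H)$ for the set of configurations that result from $(P,H)$-executions starting at $C$. A process is \emph{$H$-stopped} if it has decided or its next step updates an object of $H$. Such a process takes no steps in a $(P,H)$-execution, and every process that runs alone eventually becomes $H$-stopped. Two configurations are \emph{close} if they agree on the values of all objects and on the states of all but at most two processes. We abbreviate $P\setminus\{p\}$ to $P-p$.

\begin{definition}
Let $C$ be reachable. A configuration of $S(C,P,H)$ is \emph{terminal} if some process of $P$ is $H$-stopped in it. A \emph{race} is a tuple $(C,P,H,\omega)$, where $\omega$ assigns an \emph{outcome} in $\{0,1\}$ to each terminal configuration, such that
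\begin{itemize}
\item[(R1)] a $(P,H)$-execution from a terminal configuration does not change the outcome, and
\item[(R2)] close terminal configurations have the same outcome.
\end{itemize}
The race is \emph{bivalent} if both outcomes occur. For $E\in S(C,P,H)$ and nonempty $Q\subseteq P$, the \emph{valency} $\Val(E,Q)$ is the set of outcomes of the terminal configurations in $S(E,Q,H)$.
\end{definition}

The valency is nonempty. It cannot grow when $Q$ shrinks or when a process of $Q$ takes a step, and it equals $\{\omega(E)\}$ if $E$ is terminal. The \emph{restriction} $(E,Q,H,\omega)$ is again a race. By (R1), it is bivalent if and only if $\Val(E,Q)=\{0,1\}$.

\begin{obs}\label{obs:start}
Let $n\geq3$, let $C$ be an initial configuration in which both inputs occur, let $P$ be the set of all processes, and let $\omega$ give the decided value. Then $(C,P,\emptyset,\omega)$ is a bivalent race.
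\end{obs}
\begin{proof}
Agreement gives (R1). Given two close configurations, some process has the same state in both, and it decides the same value when it runs alone from either. This gives (R2). By validity, a process running alone from $C$ decides its own input, so the race is bivalent.
\end{proof}

\begin{lemma}\label{lem:remove}
A bivalent race $(C,P,H,\omega)$ with $|P|\geq3$ has a bivalent restriction $(D,P-q,H,\omega)$, for some $D\in S(C,P,H)$ and $q\in P$.
\end{lemma}
\begin{proof}
Otherwise $\Val(E,P-q)$ is a singleton for all $E\in S(C,P,H)$ and $q\in P$. Its element $u(E)$ does not depend on $q$, because any two of the sets $P-q$ have a process in common. A step of $p$ does not change $u$, as we see by choosing $q\neq p$. So $u$ is constant. It equals $\omega$ on terminal configurations, which contradicts bivalence.
\end{proof}

\begin{lemma}\label{lem:dichotomy}
Let $(C,P,H,\omega)$ be a bivalent race with $|P|\geq5$, let $r\notin H$ be an object, and let $H'=H\cup\{r\}$. There is a configuration $D\in S(C,P,H)$ for which one of the following holds.
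\begin{itemize}
\item[(A)] Some $p\in P$ is about to update $r$ in $D$, and $(D,P-p,H,\omega)$ is bivalent.
\item[(B)] There is a bivalent race $(D,P,H',\omega')$ such that, whenever $p\in P$ is $H'$-stopped in $E\in S(D,P,H')$, the original race has $\Val(E,P-p)=\{\omega'(E)\}$.
\end{itemize}
\end{lemma}
\begin{proof}
Write $S=S(C,P,H)$, and suppose that (A) holds for no $D\in S$. Let $p\in P$ be $H'$-stopped in $E\in S$. Then $\Val(E,P-p)$ is a singleton: by (R1) if $p$ is $H$-stopped, and by the failure of (A) otherwise. As in Lemma~\ref{lem:remove}, its element does not depend on the choice of $p$. Call it $\omega'(E)$.

We check (R1) and (R2) for $\omega'$ on all of these configurations. During a $(P,H')$-execution, $p$ remains stopped and $\Val(\cdot,P-p)$ cannot grow, so (R1) holds. Now let $E,E'\in S$ be close, with $H'$-stopped processes $p$ and $p'$. Since $|P|\geq5$, some $z\in P\setminus\{p,p'\}$ has the same state in both. Run $z$ alone from each until it is $H$-stopped. The two results are close terminal configurations of the original race, and their outcomes are $\omega'(E)$ and $\omega'(E')$. These are therefore equal.

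Thus $(D,P,H',\omega')$ is a race for every $D\in S$, and it remains to find one that is bivalent. Assume instead that each has a single outcome $u(D)$. The function $u$ has three properties.
\begin{itemize}
\item[(i)] It equals $\omega'$ where $\omega'$ is defined, and hence equals $\omega$ where $\omega$ is defined.
\item[(ii)] It is unchanged by a step of a $(P,H)$-execution that does not update $r$.
\item[(iii)] It takes equal values on close configurations of $S$.
\end{itemize}
The first two are immediate. For the third, run a process of $P$ that has the same state in both configurations until it is $H'$-stopped, and apply (R2) for $\omega'$.

The original race is bivalent, so $u$ is not constant. By (ii), there are $E\in S$ and an update $e$ of $r$, by some $p\in P$, with $u(Ee)\neq u(E)$. Run a process $z\in P-p$ alone from $E$ until it is $H$-stopped, through configurations $E=E_0,E_1,\ldots,E_m$. Since $p$ is $H'$-stopped in $E$, we have $\omega(E_m)=\omega'(E)=u(E)$. By (R1) and (i), $u(E_me)=u(E)$.

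Consider the step $s$ from $E_i$ to $E_{i+1}$. If $s$ is a read or an update of $r$, then $E_ise$ and $E_ie$ differ only in the states of $z$ and $p$, so they are close. If $s$ updates another object, then $E_ise=E_ies$. By (iii) in the first case and (ii) in the second, $u(E_{i+1}e)=u(E_ie)$. Hence $u(E_me)=u(Ee)\neq u(E)$, a contradiction.
\end{proof}

Repeated use of alternative (B) produces a sequence of nested races.

\begin{definition}
A \emph{tower} of height $M$, with \emph{base} $C$ and \emph{pool} $P$, where $|P|\geq2$, is a sequence of races $(C,P,H_j,\omega_j)$, $0\leq j\leq M$, with $\emptyset=H_0\subset H_1\subset\cdots\subset H_M$, such that for $1\leq j\leq M$,
\begin{equation}\label{eq:link}
\Val_{j-1}(E,P-p)=\{\omega_j(E)\}\quad\text{whenever $p\in P$ is $H_j$-stopped in $E\in S(C,P,H_j)$.}
\end{equation}
Here $\Val_{j-1}$ denotes valency in race $j-1$. The tower is \emph{bivalent} if its top race, race $M$, is bivalent.

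For $i\leq j$, the pair $(i,j)$ \emph{forces} the bit $b$ if $\omega_i(E)=b$ for every $E\in S(C,P,H_j)$ in which some process of $P$ is $H_i$-stopped.
\end{definition}

Informally, $(i,j)$ forces $b$ if race $i$ cannot have outcome $1-b$ until an object of $H_j\setminus H_i$ has been updated. Applying~\eqref{eq:link} to races $i+1,\ldots,j$ shows that
\begin{equation}\label{eq:same}
\omega_i(E)=\omega_j(E)\quad\text{whenever $i\leq j$ and a process of $P$ is $H_i$-stopped in $E\in S(C,P,H_j)$.}
\end{equation}

We change a tower in three ways: by moving its base within $S(C,P,H_M)$, by shrinking its pool, and by adding a race at the top. These changes preserve~\eqref{eq:link} for the existing races, and a pair that forces a bit continues to do so. In particular, applying Lemma~\ref{lem:remove} or Lemma~\ref{lem:dichotomy} to the top race turns a bivalent tower into another bivalent tower.

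\begin{lemma}\label{lem:phase}
A bivalent tower of height $i$ whose pool has at least $T+5$ processes can be changed, removing at most $T+1$ processes from the pool, into a bivalent tower of some height $j>i$ in which $(i,j)$ forces a bit.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the top race of the given tower. Use Lemma~\ref{lem:remove} to remove a process $q$ from the pool. We maintain a set $R$ of further removed processes, initially empty, which are about to update distinct objects outside $H_i$. We call these objects \emph{covered}, and we let $\beta$ consist of one step by each process of $R$. Let $C$, $P$ and $H$ denote the current base, pool and top set of objects. An object is \emph{fixed} if it is covered or belongs to $H$. The value of a fixed object in $E\beta$ is the same for all $E\in S(C,P,H)$.

Let $\sigma$ be the execution in which $q$ runs alone from $C\beta$ until it is $H_i$-stopped. If $\sigma$ accesses an object that is not fixed, let $r$ be the first such object, and apply Lemma~\ref{lem:dichotomy} to the top race and $r$. In case (A) we move $p$ from the pool to $R$, and in case (B) we add the new race to the tower. Either way $r$ becomes fixed, and the objects fixed earlier keep their values in $C\beta$. So the longest prefix of $\sigma$ that accesses only fixed objects grows. Since $\sigma$ never has more than $T$ steps, after at most $T$ repetitions it accesses only fixed objects. The pool has at least five processes at each repetition.

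Let $j$ be the final height. For every $E\in S(C,P,H_j)$, process $q$ performs the same execution $\sigma$ from $E\beta$, and $E\beta\sigma$ is a terminal configuration of $\Gamma$. We claim that its outcome in $\Gamma$ does not depend on $E$. Let $e$ be a step from $E$, by $p\in P$, that updates no object of $H_j$. If $e$ is a read or updates a covered object, then $Ee\beta\sigma$ and $E\beta\sigma$ differ at most in the states of $p$ and one process of $R$, and (R2) applies. Otherwise $e$ updates an object that $\beta\sigma$ does not access. Then $Ee\beta\sigma=E\beta\sigma e$, and (R1) applies. This proves the claim.

Call the common outcome $b$. If a process of $P$ is already $H_i$-stopped in $E$, then (R1) for $\Gamma$ gives $\omega_i(E)=b$. So $(i,j)$ forces $b$. Finally, $j\neq i$ because the top race is bivalent.
\end{proof}

For the next two lemmas, fix a bivalent tower of height $M$, with base $C$ and pool $P$, and fix a bit $c$. Suppose that $0=j_0<j_1<\cdots<j_L=M$, and let $G$ be the set of those $j_k$, $k\geq1$, for which $(j_{k-1},j_k)$ forces $1-c$. The \emph{layer} of $j_k\in G$ is $H_{j_k}\setminus H_{j_{k-1}}$. Distinct layers are disjoint. A configuration is \emph{$j$-locked} if it is a terminal configuration of race $j$ with outcome $c$.

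\begin{lemma}\label{lem:layer}
If $j\in G$ and $E$ is $j$-locked, then every process of $P$ that runs alone from $E$ updates an object in the layer of $j$.
\end{lemma}
\begin{proof}
Write $j=j_k$ and $i=j_{k-1}$. Run the process until it is $H_j$-stopped. The resulting configuration $E'$ has $\omega_j(E')=c$, by (R1). If the process were $H_i$-stopped, then~\eqref{eq:same} would give $\omega_i(E')=c$, although $(i,j)$ forces $1-c$. So its next step updates an object of $H_j\setminus H_i$.
\end{proof}

\begin{lemma}\label{lem:halve}
If $|P|\geq T+3$, then $|G|\leq T2^T$.
\end{lemma}
\begin{proof}
Assume that $G\neq\emptyset$. Let $Q\subseteq P$, and let $E$ be $j$-locked with $j\geq1$. A \emph{$Q$-descent} from $E$ at level $j$ is obtained by choosing a process $p\in P$ that is $H_j$-stopped in $E$ and performing a $(Q-p,H_{j-1})$-execution that ends with some process of $P$ being $H_{j-1}$-stopped. One exists whenever $|Q|\geq2$. By~\eqref{eq:link} it ends in a $(j-1)$-locked configuration, so it can be followed by a descent at level $j-1$ if $j\geq2$.

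Choose any $q\in P$. We maintain an interval $[\ell,h]$ of levels, an $h$-locked configuration $D$, a partition of $P-q$ into sets $Q$ and $R$, and a set $F$ of objects, with two properties.
\begin{itemize}
\item[(a)] In $D$, the processes of $R$ are about to update distinct objects of $F\setminus H_h$.
\item[(b)] No other object of $F$ is updated by any sequence of $Q$-descents that starts from $D$ at level $h$ and ends at a level at least $\ell$.
\end{itemize}
Initially $[\ell,h]=[0,M]$, the sets $R$ and $F$ are empty, and $D$ is any $M$-locked configuration. One exists because the tower is bivalent.

Let $\beta$ consist of one step by each process of $R$, and let $\sigma$ be the execution in which $q$ runs alone from $D\beta$ until it decides. Suppose that $\sigma$ accesses an object outside $F$, and let $r$ be the first. Choose $m$ so that each of $[\ell,m]$ and $[m,h]$ contains at least half of $G\cap[\ell,h]$. We add $r$ to $F$ and restore (a) and (b) as follows.

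If no sequence of $Q$-descents from $D$ that ends at a level at least $m$ updates $r$, replace the interval by $[m,h]$. Otherwise, cut such a sequence just before its first update of $r$. Say that this update is by $z$, in a descent at level $j>m$ with chosen process $p$. Then $r\notin H_{j-1}$, so $r\notin H_m$. Complete this descent by running a process of $Q\setminus\{p,z\}$ alone until it is $H_{j-1}$-stopped, and continue with $(Q-z)$-descents to level $m$. Let the result be the new $D$, move $z$ from $Q$ to $R$, and replace the interval by $[\ell,m]$. Property (a) holds. So does (b), since every sequence of descents from the new $D$ continues a sequence of descents from the old one.

In both cases the objects that were already in $F$ keep their values in $D\beta$, so the longest prefix of $\sigma$ that accesses only $F$ grows. There are therefore at most $T$ repetitions, and $|Q|\geq3$ before each. At the end, $\sigma$ accesses only $F$, we have $|Q|\geq2$, and $|G\cap[\ell,h]|\geq|G|/2^T$.

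Let $j\in G\cap[\ell,h]$, and perform $Q$-descents from $D$ to a $j$-locked configuration $E$. By (a) and (R1), $E\beta$ is $j$-locked too. By (a) and (b), $q$ performs $\sigma$ when it runs alone from $E\beta$. So $\sigma$ updates an object in the layer of $j$, by Lemma~\ref{lem:layer}. The layers are disjoint and $\sigma$ has at most $T$ steps, so $|G\cap[\ell,h]|\leq T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $L=T2^{T+1}+1$, and suppose that the inequality fails, so that $n\geq L(T+1)+T+3$. Then $T\geq1$, since processes with different inputs cannot agree without taking steps. Observation~\ref{obs:start} gives a bivalent tower of height $0$. Apply Lemma~\ref{lem:phase} to it $L$ times. The pool has at least $2T+4\geq T+5$ processes before each application, and at least $T+3$ after the last. We obtain heights $0=j_0<\cdots<j_L$ such that each pair $(j_{k-1},j_k)$ forces a bit. For some $c$, more than $T2^T$ of these pairs force $1-c$. This contradicts Lemma~\ref{lem:halve}.
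\end{proof}

\subsection{Necessity of the Hypotheses}\label{ssec:hyp}

Each of the following changes to the setting makes a constant number of solo steps sufficient.

\begin{example}{\it The objects must be restricted.}
With one compare-and-swap object, each process can try to replace the initial value by its input and learn the winning value in the same step.
\end{example}

\begin{example}{\it Earlier contention must be allowed.}
In the algorithm of Section~\ref{sec:upper}, a process that runs alone from an initial configuration decides in $O(1)$ steps (Lemma~\ref{lem:safe}).
\end{example}

\begin{example}{\it The processes must learn a common value.}
In leader election, a loser need not learn who won, and $O(1)$ solo steps suffice from every reachable configuration~\cite{AE26}.
\end{example}

\section{A Logarithmic Algorithm}\label{sec:upper}

We now match the lower bound using only registers, and without identifiers.

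\begin{theorem}\label{thm:upper}
There is an anonymous binary consensus algorithm for $n$ processes that uses only registers and has solo step complexity $O(\log n)$.
\end{theorem}

Sections~\ref{ssec:blocks} and~\ref{ssec:algorithm} describe the algorithm, and Section~\ref{ssec:upperproof} proves the theorem. Section~\ref{ssec:multi} treats arbitrary input values. All shared bits are initially false unless stated otherwise.

\subsection{Gates and Conflict Detectors}\label{ssec:blocks}

A \emph{gate} accepts a proposal $u\in\{0,1\}$ and returns a \emph{grade} in $\{0,1,2,3,4\}$. It has bits $a_0,a_1$ and $b_0,b_2,b_4$. To propose $u$, a process sets $a_u$ and reads $a_{1-u}$. It lets $g=2$ if that bit is set, and $g=4u$ otherwise. It then sets $b_g$. If $g>0$ and it reads $b_{g-2}$ as set, it returns $g-1$. Failing that, if $g<4$ and it reads $b_{g+2}$ as set, it returns $g+1$. Otherwise it returns $g$.

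A \emph{conflict detector} accepts a positive integer $k$ and returns true or false. It has bits $d_{i,0},d_{i,1}$ for $1\leq i\leq\lceil\log_2(n+1)\rceil$. Writing $k_i$ for the $i$th least significant binary digit of $k$, the caller sets every $d_{i,k_i}$ and then reads every $d_{i,1-k_i}$. It returns true if none of the bits that it reads is set.

\begin{lemma}\label{lem:blocks}
The following hold for any number of calls, by any processes.
\begin{itemize}
\item[(a)] A gate returns a grade below $4$ only if $0$ has been proposed to it, and a grade above $0$ only if $1$ has been proposed to it.
\item[(b)] Any two grades returned by a gate differ by at most $1$.
\item[(c)] Two calls of a conflict detector with different arguments in $\{1,\ldots,n\}$ do not both return true. A call that ends before any other begins returns true.
\end{itemize}
\end{lemma}
\begin{proof}
If only $u$ has been proposed, then only $a_u$ and $b_{4u}$ can be set, and every call returns $4u$. This gives (a). For the rest, note that if each of two calls sets a bit and later reads the other's bit, at least one of them finds that bit set. Applied to $a_0$ and $a_1$, this shows that all intermediate values $g$ lie in $\{c,c+2\}$ for some $c\in\{0,2\}$, so all grades lie in $\{c,c+1,c+2\}$. Applied to $b_c$ and $b_{c+2}$, it shows that $c$ and $c+2$ are not both returned. Applied to a digit in which two arguments differ, it gives the first part of (c). The second part is immediate.
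\end{proof}

\subsection{The Tree of Gates}\label{ssec:algorithm}

A \emph{node} is a finite sequence of positive integers. The \emph{root} is the empty sequence $\eps$, the children of $x$ are $x\cdot1,x\cdot2,\ldots$, and the \emph{depth} of $x$ is its length. Every node other than the root has a gate. We say that such a node is \emph{contested} once its gate has returned $1$ or $2$.

Informally, each node $x$ is an instance of consensus, whose rounds are the gates of its children. The two values are treated differently. A grade of $0$ anywhere in the tree is a final decision for $0$. A grade of $4$ at a child of $x$ means only that $1$ has won at $x$. We then mark $x$ as \emph{done}, which allows $1$ to be proposed to the next sibling of $x$. The value $1$ is decided when the root is done.

A process that receives grade $1$ or $2$ from $x\cdot t$ has two ways to continue. It can move down to $x\cdot t$ and settle the dispute there, or it can \emph{open} $x\cdot(t+1)$, which allows $0$ to be proposed to that gate. Opening is the quicker way to finish, but it must be rationed so that the last open child of $x$ is easy to find. For this purpose each process holds a \emph{name} $k$, initially $1$, and the nodes below the root have three types. Names need not be distinct.
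\begin{itemize}
\item A node of depth $3i-2$, for $i\geq1$, is \emph{private}. A process is \emph{entitled} there if its name is $i$. Entitled processes open a child instead of moving down, so these nodes limit the depth that a process can reach.
\item A node of depth $3i-1$ is \emph{public}. A process is entitled there until it has used its entitlement at that node once. These nodes prevent a process running alone from moving far down.
\item A node of depth $3i$ is a \emph{turning} node. No process is entitled there, but a process that comes up from a child may open the next child if it passes a conflict detector. These nodes prevent a process running alone from having to carry the value $1$ far up.
\end{itemize}

No process is entitled at the root. Private and turning nodes are called \emph{hinted}. They may have unboundedly many open children, so the index of the last one is kept in a register. A delayed write can spoil this hint, but its author then increases its name, and we will see that this happens at most polynomially often. A process that finds a spoiled hint opens a new child of the root.

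The shared memory is as follows. Every node $z$ has a bit $\Done[z]$. Every $z\neq\eps$ has a gate, called by $\Gate(z,u)$, and a bit $\Open[z]$, which is initially true if and only if $z$ ends in $1$. Every child $z$ of a turning node has a conflict detector, called by $\Claim(z,k)$. Every hinted node $x$ has a register $\Hint[x]$, initially $1$. No bit is ever reset. Each process keeps its current node $x$, initially $\eps$, a value $v$, initially its input, and its name $k$. It repeats the \emph{round} shown in Fig.~\ref{fig:code} until it decides.

\begin{figure}[ht]
\centering
\begin{tabular}{r@{\quad}l}
\multicolumn{2}{l}{\textbf{One round}}\\
1&\kw{if} $\Done[\eps]$ \kw{then} decide $1$\\
2&\kw{if} $x\neq\eps$ and $\Done[x]$ \kw{then}\\
3&\quad binary search for a prefix $y\cdot s$ of $x$ with $\Done[y]$ false and $\Done[y\cdot s]$ true;\ \ $x\gets y$\\
4&\quad \kw{if} $y$ is a turning node and $\Claim(y\cdot s,k)$ \kw{then} $\Advance(y,s)$\\
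5&$t\gets\Locate(x)$\\
6&\kw{if} $t=\stale$ \kw{then} $\Advance(\eps,x_1)$, where $x_1$ is the first entry of $x$;\ \ $x\gets\eps$\\
7&\kw{if} $t\in\{\stale,\busy\}$ \kw{then} end the round\\
8&\kw{if} $\Done[x\cdot t]$ \kw{then} $t\gets t+1$;\ \ $u\gets1$\\
9&\kw{else if} $t=1$ \kw{then} $u\gets v$ \kw{else} $u\gets0$\\
10&$g\gets\Gate(x\cdot t,u)$\\
11&\kw{if} $g=0$ \kw{then} decide $0$\\
12&\kw{else if} $g=4$ \kw{then} $\Done[x]\gets\true$\\
13&\kw{else if} $g=3$ \kw{then} $\Done[x\cdot t]\gets\true$\\
14&\kw{else if} entitled at $x$ \kw{then} $\Advance(x,t)$\\
15&\kw{else} $x\gets x\cdot t$;\ \ $v\gets g-1$\\[6pt]
\multicolumn{2}{l}{$\Locate(x)$}\\
16&\kw{if} $x$ is not hinted \kw{then}\\
17&\quad \kw{if} not $\Open[x\cdot2]$ \kw{then return} $1$\\
18&\quad binary search for $j$ with $\Open[x\cdot j]$ true and $\Open[x\cdot(j+1)]$ false;\ \ \kw{return} $j$\\
19&$j\gets\Hint[x]$\\
20&\kw{if} $\Open[x\cdot(j+1)]$ \kw{then}\\
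21&\quad \kw{if} $\Hint[x]\leq j$ \kw{then return} $\stale$ \kw{else return} $\busy$\\
22&\kw{if} $\Open[x\cdot j]$ \kw{then return} $j$ \kw{else return} $j-1$\\[6pt]
\multicolumn{2}{l}{$\Advance(x,t)$}\\
23&\kw{if} $x$ is hinted \kw{then}\\
24&\quad \kw{if} $\Open[x\cdot(t+1)]$ \kw{then return}\\
25&\quad $\Hint[x]\gets t+1$\\
26&\quad \kw{if} $\Open[x\cdot(t+1)]$ \kw{then} $k\gets k+1$;\ \ \kw{return}\\
27&$\Open[x\cdot(t+1)]\gets\true$
\end{tabular}
\caption{The algorithm. Statements joined by a semicolon after \kw{then} are all governed by the condition. A process is entitled at a public node if it has not yet called $\Advance$ on that node.}
\label{fig:code}
\end{figure}

Each binary search keeps two endpoints with opposite readings and halves the distance between them until they are adjacent. In line~3 the initial endpoints are $\eps$ and $x$, whose bits were read in lines~1 and~2. In line~18 they are $2$ and $n^2+2$, and the latter is taken to be not open. Both searches are well defined even if bits change while they run.

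\subsection{Proof of the Upper Bound}\label{ssec:upperproof}

Lemmas~\ref{lem:open} to~\ref{lem:once} describe how processes move through the tree, and show that both binary searches have polynomial range. Lemma~\ref{lem:done} shows that, along the path of any process, a node is done only if the nodes below it are. This one fact yields agreement (Lemma~\ref{lem:safe}) and makes the search in line~3 effective. We then show that a process running alone decides within a constant number of rounds (Lemma~\ref{lem:solo}). All statements concern executions from an initial configuration, and we use Lemma~\ref{lem:blocks}(a) without further mention.

\begin{lemma}\label{lem:open}
The following hold at all times.
\begin{itemize}
\item[(a)] Every nonempty prefix of a process's current node is contested, and $\Advance(x,t)$ is called only if $x\cdot t$ is contested.
\item[(b)] $\Locate(x)$ returns a number $t$ only if $x\cdot t$ is open, and $0$ is proposed only to open nodes. In particular, contested nodes are open.
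\item[(c)] For $t\geq2$, the value $1$ is proposed to $x\cdot t$ only if $x\cdot(t-1)$ is done.
\item[(d)] The open children of $x$ are $x\cdot1,\ldots,x\cdot\tau(x)$ for some $\tau(x)\geq1$, and all those before the last are contested.
\end{itemize}
\end{lemma}
\begin{proof}
A process moves down only in line~15, after receiving grade $1$ or $2$ from the node it enters. With lines~4, 6 and~14, this gives (a). Part (c) is lines~8 and~9.

We prove (b) by induction on time. Every number returned by $\Locate(x)$ is $1$, or the index of a child that was read as open, or $j-1$ in line~22. In the last case $j\geq2$ was written by a call $\Advance(x,j-1)$, so $x\cdot(j-1)$ was contested, and hence open by induction. A process proposes $0$ only to the child returned by $\Locate$.

For (d), if $x\cdot(t+1)$ is open, then $x\cdot t$ is contested by (a), and so it is open by (b).
\end{proof}

\begin{lemma}\label{lem:names}
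No name exceeds $n$, and no process reaches a depth greater than $3n-2$.
\end{lemma}
\begin{proof}
Say that a call of $\Advance$ \emph{fails} if it increases the caller's name. Suppose that an execution ends with the first step at which some name becomes $n+1$. In this execution, all calls $\Advance(x,t)$ with the same hinted $x$ and the same $t$ are made under the same name. For a private node this holds by entitlement, and for a turning node by Lemma~\ref{lem:blocks}(c).

Fix $k\leq n$. Some call made under name $k$ has failed. Among the pairs $(x,t)$ for which this has happened, choose the one for which $x\cdot(t+1)$ became open last. The process $p$ that opened this node had name $k$ when it did so. If $p$ later failed under name $k$, in a call $\Advance(x',t')$, then $x'\cdot(t'+1)$ would have become open between lines~24 and~26 of that call, contrary to the choice of $(x,t)$. So $p$ still has name $k$ at the end. Thus each of the names $1,\ldots,n+1$ is held at the end by one of the $n$ processes, which is impossible.

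A process with name $k$ never moves down from depth $3k-2$, and names never decrease. So its depth is always at most $3k-2$.
\end{proof}

\begin{lemma}\label{lem:locate}
If $\Locate(x)$ returns a number, then that number is at least the value of $\tau(x)$ when the call began. A call during which no other process takes a step returns $\tau(x)$ or $\stale$.
\end{lemma}
\begin{proof}
We first show that $\tau(x)\leq n^2+1$ when $x$ is not hinted. At a public node each process calls $\Advance$ at most once, so $\tau(x)\leq n+1$.

For the root, call a write of $i$ to $\Hint[y]$ \emph{late} if $y\cdot i$ is already open. After a late write, the writer's next step increases its name. By Lemma~\ref{lem:names}, each process therefore makes at most $n$ late writes, and there are at most $n^2$ in all. Suppose that $\Locate(y)$ returns $\stale$. It found $y\cdot(j+1)$ open, so $j+1$ had been written to $\Hint[y]$. At the time of that write $y\cdot1,\ldots,y\cdot j$ were open, by Lemma~\ref{lem:open}. The call then read a hint of at most $j$, so a late write to $\Hint[y]$ has occurred. Now $\Advance(\eps,s)$ is called only in line~6, and thus only after a late write at a node whose first entry is $s$. Hence $\tau(\eps)\leq n^2+1$.

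It follows that whenever $\Locate(x)$ returns a number $t$, the node $x\cdot(t+1)$ was not open at some moment of the call: either it was read as not open, or it is the upper endpoint in line~18. This proves the first assertion. A call without interference cannot return $\busy$, so the second follows from the first and Lemma~\ref{lem:open}(b).
\end{proof}

\begin{lemma}\label{lem:once}
A process moves down into any given node at most once. If $x\neq\eps$ and $u$ is proposed to $x\cdot1$, then the gate of $x$ has returned $u+1$.
\end{lemma}
\begin{proof}
Suppose that a process moves up to $y$ from a node with prefix $y\cdot s$. We claim that it never again calls the gate of $y\cdot t$ for any $t\leq s$. If it moved in line~6, then $y\cdot(s+1)$ is open, and Lemma~\ref{lem:locate} gives the claim. If it moved in line~3, then $y\cdot s$ is done, and it is open because it is contested. Any number that a later call of $\Locate(y)$ returns is at least $s$, and if it equals $s$, then line~8 increases it. This proves the claim.

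A process can leave the subtree of a node $z$ only by such a move, with $y\cdot s$ a prefix of $z$. To enter $z$ again it would have to call the gate of $y\cdot s$, so it never does. Also, a process that proposes $u$ to $x\cdot1$ has never moved up to $x$. It has therefore stayed at $x$ since entering it in line~15 with some grade $g$, and $u=v=g-1$.
\end{proof}

\begin{lemma}\label{lem:done}
The following hold at all times.
\begin{itemize}
\item[(a)] If $z\neq\eps$ is done, then its gate has returned a grade of at least $2$.
\item[(b)] If $1$ has been proposed to $x\cdot t$, then $x\cdot1,\ldots,x\cdot(t-1)$ are done, and $1$ has been proposed to each of them.
\item[(c)] If $x$ is done and the gate of $x\cdot t$ has returned a grade of at most $2$, then $x\cdot t$ is done.
\end{itemize}
\end{lemma}
\begin{proof}
We prove (a) and (b) together by induction on time. If $1$ is proposed to $x\cdot t$ with $t\geq2$, then $x\cdot(t-1)$ is done, by Lemma~\ref{lem:open}(c). By (a), $1$ was proposed to $x\cdot(t-1)$ earlier, and (b) follows. If $z$ is marked done in line~13, then its gate returned $3$. If $z\neq\eps$ is marked done in line~12, then $1$ was proposed to a child of $z$, and by (b) to $z\cdot1$. So the gate of $z$ returned $2$, by Lemma~\ref{lem:once}.

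For (c), note that $0$ was proposed to $x\cdot t$, so this node is open and its earlier siblings are contested. Thus each of the gates of $x\cdot1,\ldots,x\cdot t$ has returned a grade of at most $2$, and by Lemma~\ref{lem:blocks}(b) none of them returns $4$. Moreover, $0$ was proposed to $x\cdot1$. So if $x\neq\eps$, then the gate of $x$ has returned $1$, by Lemma~\ref{lem:once}, and it never returns $3$. Hence $x$ was marked done in line~12, after grade $4$ was returned at $x\cdot t'$ for some $t'>t$. By (b), $x\cdot t$ is done.
\end{proof}

\begin{lemma}\label{lem:safe}
The algorithm satisfies agreement and validity. If all participating processes have the same input, then each decides after $O(1)$ of its own steps.
\end{lemma}
\begin{proof}
Suppose that one process decides $1$, and another decides $0$ after receiving grade $0$ at a node $z$. Then the root is done. The gate of every nonempty prefix of $z$ has returned a grade of at most $2$, by Lemma~\ref{lem:open}(a). Applying Lemma~\ref{lem:done}(c) along the path from the root shows that $z$ is done. By Lemma~\ref{lem:done}(a), the gate of $z$ has returned a grade of at least $2$ as well as the grade $0$, contradicting Lemma~\ref{lem:blocks}(b).

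If all participating processes have input $b$, then by induction the only gate ever called is that of the root's first child, and it receives only $b$ and returns only $4b$. Every call of $\Locate$ returns in line~17, and every process decides $b$ by the first line of its second round. Since the inputs are binary, this also proves validity.
\end{proof}

\begin{lemma}\label{lem:solo}
A process that runs alone from the beginning of a round decides within ten rounds.
\end{lemma}
\begin{proof}
Let $p$ be the process. Whenever $p$ reaches line~5, its current node is not done, because of lines~1--3. By Lemmas~\ref{lem:open}(a) and~\ref{lem:done}(c), no prefix of that node is done either.

Call a node $y$ \emph{ready} if, for some $s\geq1$, the node $y\cdot(s+1)$ is open and $1$ has not been proposed to it. That child is then not contested, so $\tau(y)=s+1$, and it is not done, by Lemma~\ref{lem:done}(a). If $p$ reaches line~5 at a ready node and $\Locate$ does not return $\stale$, then $p$ proposes $0$ to this child, receives grade $0$, and decides.

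Suppose that $\Locate(x)$ does return $\stale$ in some round. The child $x_1$ of the root is not done, so by Lemma~\ref{lem:open}(c), $1$ has not been proposed to the child $x_1+1$. Line~6 therefore makes the root ready. The root is not hinted, so $p$ decides in the next round. It thus suffices to show that $p$ decides within nine rounds if $\stale$ is not returned in any of them. By Lemma~\ref{lem:locate}, line~5 then always yields $t=\tau(x)$.

\emph{Moving down.} Consider such a round at a node $x$. The node $x\cdot(t+1)$ is not open, so $0$ has not been proposed to it. If $x\cdot t$ is done, then $p$ proposes $1$ to $x\cdot(t+1)$, receives grade $4$, and marks $x$ done. If $x\cdot t$ is not done, then $p$ calls its gate, and there are four cases.
\begin{itemize}
\item The grade is $0$ or $4$. Then $p$ decides or marks $x$ done.
\item The grade is $3$. Then $p$ marks $x\cdot t$ done, and so it marks $x$ done in the next round.
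\item The grade is $1$ or $2$, and $p$ is entitled. Then $p$ opens $x\cdot(t+1)$. Since $x\cdot t$ is not done, $x$ is now ready, and $p$ decides in the next round.
\item The grade is $1$ or $2$, and $p$ is not entitled. Then $p$ moves down to $x\cdot t$, which is not done.
\end{itemize}
When $p$ moves down into a public node, it has never been there before, by Lemma~\ref{lem:once}, and so it is entitled. The last case therefore occurs at most three times in a row. Within five rounds, $p$ either decides or marks its current node done.

\emph{Moving up.} Suppose that $p$ has just marked its current node $x$ done. If $x=\eps$, it decides in the next round. Otherwise write $x=y\cdot s$. No proper prefix of $x$ is done, so in the next round line~3 moves $p$ to $y$. Since $y\cdot s$ was not done before $p$ marked it, no other process has called its conflict detector, and $1$ has not been proposed to $y\cdot(s+1)$.

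If $y\cdot(s+1)$ is open after line~4, then $y$ is ready and $p$ decides in this round. This always happens when $y$ is a turning node, because $\Claim$ returns true and an uninterrupted call of $\Advance(y,s)$ leaves $y\cdot(s+1)$ open. If $y\cdot(s+1)$ is not open, then $\tau(y)=s$ and $y\cdot s$ is done. As shown above, $p$ then marks $y$ done in this round, and the argument repeats at $y$. Within three such rounds $p$ reaches a turning node or marks the root done, so it decides within four.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
The algorithm is anonymous and uses only registers, and it solves consensus by Lemma~\ref{lem:safe}. Under any schedule, a round consists of at most one binary search over fewer than $3n$ prefixes (Lemma~\ref{lem:names}), at most one binary search over $O(n^2)$ children, at most one call of a conflict detector, and $O(1)$ other steps. So it takes $O(\log n)$ steps. A process running alone from any reachable configuration finishes its current round and, by Lemma~\ref{lem:solo}, decides within ten more.
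\end{proof}

\subsection{Arbitrary Input Values}\label{ssec:multi}

Processes with identifiers can reach consensus on arbitrary values by agreeing on an identifier one bit at a time. This standard reduction uses $\lceil\log_2n\rceil$ binary instances, but a process running alone pays the full price for at most two of them.

\begin{theorem}\label{thm:multi}
For $n$ processes with identifiers $0,\ldots,n-1$ and any set of at least two input values, the optimal solo step complexity of consensus from registers is $\Theta(\log n)$.
\end{theorem}
\begin{proof}
The lower bound is Theorem~\ref{thm:lower}. For the upper bound, each process keeps a \emph{candidate}, initially the pair of its identifier and input, and performs stages $j=1,\ldots,\lceil\log_2n\rceil$. Stage $j$ has its own copy of the binary algorithm and initially empty registers $W[j,0]$, $W[j,1]$ and $Z[j]$. Let $b$ be the $j$th bit of the candidate's identifier. The process writes its candidate to $W[j,b]$ and reads $Z[j]$. If $Z[j]$ is empty, it runs the binary algorithm with input $b$ and writes the result to $Z[j]$. Having read or computed the result $c$, it takes the contents of $W[j,c]$ as its new candidate. After the last stage it decides the input in its candidate.

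By validity of the binary algorithm, $W[j,c]$ is not empty when it is read. By induction, the identifiers in all candidates held after stage $j$ agree in their first $j$ bits. So all final candidates are the pair of one participating process.

A process running alone spends $O(\log n)$ steps finishing its current stage. It then spends $O(1)$ steps per stage until it first finds some $Z[j]$ empty, and $O(\log n)$ steps on that stage. No other process has completed stage $j$, so it is the only participant in all later stages. Each of these takes $O(1)$ steps, by Lemma~\ref{lem:safe}. The total is $O(\log n)$.
\end{proof}

\section{Conclusions and Future Research}

We have shown that a logarithmic number of uninterrupted steps is both necessary and sufficient to finish consensus after arbitrary contention. Under this measure consensus lies strictly between leader election, which takes constant time, and objects such as unbounded counters and max registers, which take linear time. Several questions remain.

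\topic{Bounded space.} Our algorithm keeps using new registers for as long as contention lasts. Can a sublinear solo step complexity be achieved with a number of registers that depends only on $n$?

\topic{The leading constant.} Theorem~\ref{thm:lower} gives $(1-o(1))\log_2n$ steps, whereas our algorithm performs several binary searches. We do not know whether the optimal constant is $1$, or whether it depends on the availability of identifiers.

\topic{Adaptivity.} The algorithm takes $O(1)$ steps when the inputs agree and $O(\log n)$ solo steps otherwise. It would be useful to have a bound that is logarithmic in the number of processes that actually participate, with no knowledge of $n$.

\topic{Randomization.} Our lower bound is for deterministic algorithms. Does it extend to the expected length of solo executions of randomized algorithms?

\end{document}
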